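\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{assume}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{facts}[thm]{Facts}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\spann}{span}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
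\newcommand{\ep}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\be}{\begin{enumerate}[(1)]}
\newcommand{\ee}{\end{enumerate}}

\begin{document}
\title{Infinite index subfactors and permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a closed transitive permutation group $G$ of a countable set, we consider II$_1$-factors graded by $G$, together with the subfactor supported on a point stabilizer. We show that a hyperfinite subfactor of this kind exists exactly when $G$ is amenable as a topological group, and that it is then unique. When $G$ has no nontrivial abelian normal subgroup, the standard invariant determines $G$, and so it classifies these subfactors. As a corollary, if $\Gamma$ is a countable amenable group and $H$ is a subgroup satisfying a conjugacy class condition, then $LH\subset L\Gamma$ depends only on the closure of $\Gamma$ in $\Sym(\Gamma/H)$. The subgroup need not be normal or commensurated.

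We also find an obstruction to hyperfiniteness which has no finite index counterpart. For Thompson's groups $F\subset T$, all higher relative commutants of $LF\subset LT$ are finite dimensional, but no hyperfinite subfactor has this standard invariant.
\end{abstract}

\section{Introduction}

\subsection{Classification at finite and infinite index}

Popa proved in \cite{Po94} that a finite index hyperfinite subfactor with amenable standard invariant is determined by that invariant. Without amenability, existence and uniqueness are both delicate. It is not known whether every finite index standard invariant comes from a hyperfinite subfactor \cite{JMS}. Recently, Wan and Wu constructed irreducible hyperfinite subfactors of every index at least $16$ \cite{WW}, and Bisch and Nicoara found a continuum with the Temperley-Lieb invariant at every index at least $20$ \cite{BN}.

An infinite index subfactor $A\subset B$ also has a Jones tower and a standard invariant. These were studied in \cite{EN,Bu,Pe}, and Jones and Penneys located the GICAR algebras inside every such invariant \cite{JP}. The main classification theorems at infinite index concern actions of groups, Kac algebras, and rigid tensor categories \cite{Oc,MT,To,Ni,HM}. There, either $L^2(B)$ is a sum of finite index $A-A$ bimodules, or the inclusion has depth $2$. The example $R\rtimes\Stab(1)\subset R\rtimes S_\infty$ of \cite{Pe,JP} is of neither kind, although its higher relative commutants are finite dimensional.

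\begin{quest}
Which infinite index standard invariants come from hyperfinite subfactors, and when does the invariant determine the subfactor?
\end{quest}

We take up this question for the invariants of permutation groups.

\subsection{Subfactors from permutation groups}

Let $G$ be a closed transitive group of permutations of a countable set $I$. A \underline{$G$-subfactor} is an inclusion $A\subset B$ in which $B$ is graded by a countable dense subset of $G$, the part of $B$ supported on any open subgroup is irreducible, and $A$ is the part supported on a point stabilizer (Definition \ref{defn:graded}). Group factors and crossed products give many examples.

\begin{thm}\label{thm:main}
There is a hyperfinite $G$-subfactor if and only if $G$ is amenable as a topological group. Any two hyperfinite $G$-subfactors are isomorphic.
\end{thm}

For $G$ discrete and acting on itself, this contains Ocneanu's uniqueness of $R\subset R\rtimes G$ \cite{Oc}. For inclusions of equivalence relations, the index cocycle of \cite{FSZ} leads to the classification of cocycles with dense range in \cite{GS}. Our subfactors come with no Cartan subalgebra, and the degree $e$ part of $B$ may be just $\C$, so the theorem applies to group factors.

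\begin{cor}\label{cor:groups}
Let $\Gamma$ be an infinite countable amenable group, and let $H$ be a subgroup such that
\begin{equation}\label{eq:icc}\tag{C}
\{hgh^{-1}: h\in H_0\}\text{ is infinite for all } g\in\Gamma\setminus\{e\}
\end{equation}
whenever $H_0$ is an intersection of finitely many conjugates of $H$. Then $LH\subset L\Gamma$ depends, up to isomorphism, only on the closure of the image of $\Gamma$ in $\Sym(\Gamma/H)$. It is isomorphic to $R\rtimes H\subset R\rtimes\Gamma$ for any outer action of $\Gamma$ on $R$, and $LH$ contains a Cartan subalgebra of $L\Gamma$.
\end{cor}

The uniqueness proof follows Popa's method of combining a F{\o}lner condition with local quantization \cite{Po86,Po94}. The additional ingredient is a hypertrace adapted to the cosets of every open subgroup. It produces matrix algebras labelled by cosets, and these can be refined and copied from one $G$-subfactor to another. Existence uses a random walk, as in \cite{CW,GS,ST}.

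Write $\cS(A\subset B)$ for the tower $(A_1'\cap A_{2n+1})_{n\geq0}$ with its tensor product and the odd Jones projection $e_3$ (Section \ref{sec:centralizers}). This is only a part of the standard invariant, which makes the next two theorems stronger.

\begin{thm}\label{thm:invariant}
Let $A\subset B$ be a hyperfinite $G$-subfactor and $\widetilde A\subset\widetilde B$ a hyperfinite $\widetilde G$-subfactor. Suppose $G$ has no nontrivial abelian normal subgroup. The following are equivalent:
\be
\item the two subfactors are isomorphic,
\item $\cS(A\subset B)\cong\cS(\widetilde A\subset\widetilde B)$, and
\item $G$ and $\widetilde G$ are isomorphic as permutation groups.
\ee
\end{thm}

Some hypothesis is needed for $(1)\Rightarrow(3)$, already for finite groups \cite{KS}. The role of abelian normal subgroups is familiar from the work of Etingof and Gelaki on isocategorical groups \cite{EG}.

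\subsection{Standard invariants which are not hyperfinite}

The invariant of $R\subset R\rtimes\mathbb F_2$ is not that of a hyperfinite subfactor, simply because one of its relative commutants is not injective. Vaes found a subtler obstruction at depth $2$ \cite{Va}. We show that finite dimensional relative commutants do not guarantee a hyperfinite model either.

\begin{thm}\label{thm:thompson}
For Thompson's groups $F\subset T$, all higher relative commutants of the irreducible subfactor $LF\subset LT$ are finite dimensional. There is no hyperfinite subfactor $A\subset B$ with $\cS(A\subset B)\cong\cS(LF\subset LT)$.
\end{thm}

No grading is assumed on $A\subset B$ here. The general statement is Theorem \ref{thm:measure}.

\subsection{Examples}

All countable amenable highly transitive groups without nontrivial finitary elements give the same subfactor $LH\subset L\Gamma$, namely the $S_\infty$ example of \cite{Pe,JP}. They include the topological full groups of all minimal Cantor systems (Example \ref{ex:highly}). Of the five closed highly homogeneous groups, exactly three have a hyperfinite model (Corollary \ref{cor:five}).

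\subsection{Outline}

Section \ref{sec:graded} introduces graded factors and computes their centralizer algebras. In Section \ref{sec:blocks}, we approximate a hyperfinite graded factor by labelled matrix algebras. Theorems \ref{thm:main} and \ref{thm:invariant} are proved in Section \ref{sec:classification}, and Theorem \ref{thm:thompson} in Section \ref{sec:obstruction}.

\subsection{Open problems}

Our results fall short of a full analogue of Popa's theorem. Uniqueness is proved among graded subfactors, and we do not know whether every hyperfinite subfactor with the invariant of $G$ is a $G$-subfactor. Without a grading, our necessary condition for existence is weaker than amenability of $G$. We also do not know whether $(2)\Rightarrow(1)$ in Theorem \ref{thm:invariant} holds for all $G$.

Nothing here settles the problem, recalled in \cite{JP}, of determining the indices of hyperfinite Temperley-Lieb subfactors. Our obstruction always vanishes at finite index (Remark \ref{rem:finite}).

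\section{Permutation groups and graded factors}\label{sec:graded}

This section fixes notation and collects the elementary properties of graded factors. All factors have separable predual, $\tau$ is the normalized trace, and $R$ is the hyperfinite II$_1$-factor.

\subsection{Closed permutation groups}

\begin{nota}\mbox{}
\begin{itemize}
\item $I$ is a countable set with a base point $o$, and $\Sym(I)$ carries the topology of pointwise convergence.
\item $G$ is a closed transitive subgroup of $\Sym(I)$, and $K$ is the stabilizer of $o$. A permutation lies in $G$ exactly when it preserves every $G$-orbit in every $I^n$.
\item For $\bar a\in I^n$, $G_{\bar a}$ is the stabilizer of $\bar a$. These open subgroups form a neighborhood basis at $e$.
\item $\pi$ is the permutation representation of $G$ on $\ell^2(I^n)$, for any $n$.
\item $\cU(G)$ is the algebra of bounded functions on $G$ which are constant on the cosets $Wg$ of some open subgroup $W$.
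\end{itemize}
\end{nota}

The algebra $\cU(G)$ is norm dense in the bounded functions on which left translation is norm continuous. Hence $G$ is \underline{amenable} as a topological group exactly when $\cU(G)$ has a left invariant mean. We need the following standard Reiter condition (compare \cite{ST}).

\begin{lem}\label{lem:reiter}
Suppose $G$ is amenable. Let $S\subset G$ be finite, $V$ an open subgroup, and $\ep>0$. There are a finite set $J$ with $|J|\geq2$ and a map $\gamma:J\to G$ with the following property. For $l$ uniform in $J$ and every $h\in S$, the distributions of $Vh\gamma(l)$ and $V\gamma(l)$ are at distance less than $\ep$ in $\ell^1(V\backslash G)$.
\end{lem}
\begin{proof}
An invariant mean is a weak* limit of finitely supported probability measures on $G$. Along this net, the differences of the pushforwards under $g\mapsto Vhg$ and $g\mapsto Vg$ tend weakly to $0$ in $\bigoplus_{h\in S}\ell^1(V\backslash G)$. So some convex combination makes them small in norm. We may take its weights rational, and we list each point with the corresponding multiplicity.
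\end{proof}

\subsection{Graded factors}

\begin{defn}\label{defn:graded}
A \underline{$G$-graded factor} is a II$_1$-factor $B$ with subspaces $(B_g)_{g\in G}$ such that
\begin{enumerate}[(G1)]
\item $1\in B_e$, $B_gB_h\subset B_{gh}$, $B_g^*=B_{g^{-1}}$, and $\tau(B_g)=0$ for $g\neq e$,
\item the $B_g$ span a weakly dense subalgebra, and $\{g:B_g\neq0\}$ is dense in $G$, and
\item for every open subgroup $V$, only scalars in $B$ commute with $\bigcup_{g\in V}B_g$.
\end{enumerate}
For $S\subset G$, let $P_S$ be the projection of $L^2(B)$ onto the closed span of $\bigcup_{g\in S}B_g$, and put $B[S]=\{x\in B:P_S\widehat x=\widehat x\}$. A \underline{$G$-subfactor} is an inclusion isomorphic to $B[K]\subset B$ for some $G$-graded factor $B$.
\end{defn}

\begin{facts}\label{facts:graded}\mbox{}
\be
\item The projections $P_g$ are orthogonal with sum $1$, so only countably many are nonzero. We have $B[S]\cap B[S']=B[S\cap S']$ and $B[S]^*=B[S^{-1}]$.
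\item Each $x\in B[S]$ maps the range of $P_{S'}$ into the range of $P_{SS'}$. To see this, apply $x$ to a homogeneous element of $B$, and approximate $x$ in $L^2$. In particular, $B[S]B[S']\subset B[SS']$.
\item For a subgroup $V$, $B[V]$ is the von Neumann algebra generated by $\bigcup_{g\in V}B_g$, and $P_V$ implements the conditional expectation onto it. If $V$ is open, then $B[V]$ is an irreducible II$_1$-subfactor by (G3).
\ee
\end{facts}

\begin{lem}\label{lem:coset}
Let $W$ be an open subgroup and $g\in G$.
\be
\item The polar part of an element of $B[Wg]$ lies in $B[Wg]$.
\item If $p\in B[W]$ and $q\in B[g^{-1}Wg]$ are projections of equal trace, there is a $v\in B[Wg]$ with $vv^*=p$ and $v^*v=q$.
\ee
\end{lem}
\begin{proof}
The space $B[Wg]$ is a bimodule over the factors $B[W]$ and $B[g^{-1}Wg]$. If $x\in B[Wg]$, then $xx^*$ and $x^*x$ lie in these two factors. The polar part of $x$ is the $L^2$-limit of $x(x^*x+\ep)^{-1/2}$, which proves (1).

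Since $Wg$ is open, $B[Wg]\neq0$ by (G2). As both algebras are factors, $p_0B[Wg]q_0\neq0$ for all nonzero projections $p_0\in B[W]$ and $q_0\in B[g^{-1}Wg]$. By (1), a maximal partial isometry $v\in pB[Wg]q$ satisfies $vv^*=p$ or $v^*v=q$. Equality of the traces gives both.
\end{proof}

\begin{ex}\label{ex:groups}
Let $H$ be a subgroup of an infinite countable group $\Gamma$. Let $I=\Gamma/H$, and let $G$ be the closure of the image of $\Gamma$.
\be
\item Suppose $\Gamma$ acts outerly on a II$_1$-factor $P$. Grade $P\rtimes\Gamma$ by giving $Pu_\gamma$ the degree of the image of $\gamma$. Since $P$ is irreducible in the crossed product, $P\rtimes H\subset P\rtimes\Gamma$ is a $G$-subfactor.
\item Suppose \eqref{eq:icc} holds, and grade $L\Gamma$ in the same way. The preimage of an open subgroup contains one of the groups $H_0$. An element commuting with $LH_0$ has Fourier coefficients which are constant on $H_0$-conjugacy classes, so it is a scalar. Thus $LH\subset L\Gamma$ is a $G$-subfactor.
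\ee
\end{ex}

\begin{lem}\label{lem:icc}
Let $\Gamma\subset\Sym(I)$ be transitive with point stabilizer $H$. Suppose each $g\neq e$ moves infinitely many points, and the pointwise stabilizer of each finite set $E$ has only infinite orbits in $I\setminus E$. Then \eqref{eq:icc} holds.
\end{lem}
\begin{proof}
Let $H_0$ be the pointwise stabilizer of $E$, and let $g\neq e$. Choose $a$ with $ga\notin E\cup\{a\}$. As $h$ runs through the elements of $H_0$ fixing $a$, the point $hgh^{-1}(a)=h(ga)$ takes infinitely many values.
\end{proof}

\subsection{The centralizer algebras}\label{sec:centralizers}

Let $A=A_0\subset A_1=B$ be any II$_1$-subfactor, with Jones tower $(A_n)$. Put
$$
X=L^2(B)\otimes_AL^2(B),\qquad X^n=\bigotimes\nolimits_B^nX,\qquad \cQ_n=\End_{B-B}(X^n).
$$
Then $\cQ_n\cong A_1'\cap A_{2n+1}$ \cite{EN,Bu}. On $X^2\cong\bigotimes_A^3L^2(B)$ we have the projection $d=\id\otimes_Ae_1\otimes_A\id$, which is the odd Jones projection $e_3$ \cite[Section 5.3]{JP}. We write $\cS(A\subset B)$ for the sequence $(\cQ_n)$ together with $d$ and the tensor product maps $\cQ_m\times\cQ_n\to\cQ_{m+n}$.

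\begin{prop}\label{prop:centralizers}
For a $G$-subfactor, $\cQ_n\cong\End_G(\ell^2(I^n))$ for all $n$, compatibly with tensor products. The projection $d$ corresponds to the indicator function of the diagonal in $I^2$.
\end{prop}
\begin{proof}
If $x\in B_g$ and $x'\in B_{g'}$, then $E_A(x'^*x)$ equals $x'^*x$ when $go=g'o$, and it is $0$ otherwise. Hence $x\otimes y\mapsto\delta_{go}\otimes xy$ is an isometry $X\to\ell^2(I)\otimes L^2(B)$ of right modules. It is onto, because each $B[gK]$ contains a unitary by Lemma \ref{lem:coset}.

For any bimodule $Y$, this identifies $X\otimes_BY$ with $\ell^2(I)\otimes Y$. By induction, $X^n\cong\ell^2(I^n)\otimes L^2(B)$, where $x\in B_g$ acts on the left as $\pi(g)\otimes x$.

A right module map is a matrix $(t_{\bar a\bar b})$ over $B$. It is a bimodule map exactly when $t_{g\bar a,g\bar b}\,x=x\,t_{\bar a\bar b}$ for all $g$ and all $x\in B_g$. Taking $g\in G_{\bar a}\cap G_{\bar b}$ and using (G3), we see that each entry is a scalar. By (G2), the condition then says that the matrix is $G$-invariant. Under $X^m\otimes_BX^n\cong\ell^2(I^m)\otimes X^n$, tensor products of such matrices are the usual ones.

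Finally, for $x\in B_g$ and $y\in B_h$, the vector $x\otimes y\otimes w\in X^2$ maps to $\delta_{go}\otimes\delta_{gho}\otimes xyw$. This lies on the diagonal exactly when $h\in K$.
\end{proof}

\section{Approximation by labelled matrix algebras}\label{sec:blocks}

Let $B$ be a $G$-graded factor. We now define the matrix subalgebras used in the classification, and we show that there are enough of them when $B$ is hyperfinite.

\subsection{Blocks}

\begin{defn}
Let $W$ be an open subgroup. A \underline{$W$-block} is a finite family $v=(v_1,\dots,v_n)$ in $B$ such that
\begin{itemize}
\item $v_i^*v_j=\delta_{ij}\,q(v)$ for a nonzero projection $q(v)$, called the \underline{base}, and
\item each $v_i$ lies in $B[c_i]$ for a coset $c_i=Wg_i$, called its \underline{label}.
\end{itemize}
Labels may repeat. The \underline{support} of $v$ is $s(v)=\sum_iv_iv_i^*$. We also put
$$
D(v)=\spann\{v_iv_j^*\}\cong M_n(\C)\qquad\text{and}\qquad W_v=\bigcap_ig_i^{-1}Wg_i.
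$$
\end{defn}

The open subgroup $W_v$ depends only on the labels, and $c_iW_v=c_i$. By Facts \ref{facts:graded}, $s(v)\in B[W]$ and $q(v)\in B[W_v]$.

\begin{lem}\label{lem:blocks}\mbox{}
\be
\item For every nonzero projection $z\in B[W]$ and all $c_1,\dots,c_n\in W\backslash G$, there is a $W$-block with support $z$ and labels $c_1,\dots,c_n$.
\item If $v$ is a $W$-block, then $E_{B[W]}(v_iv_j^*)$ equals $v_iv_j^*$ when $c_i=c_j$, and it is $0$ otherwise.
\item Let $v$ be a $W$-block with labels $Wg_i$, and let $w$ be a $W_v$-block with labels $W_vh_k$ and support $q(v)$. Then $vw=(v_iw_k)_{i,k}$ is a $W$-block with labels $Wg_ih_k$ and support $s(v)$. Moreover,
$$
v_iv_j^*=\sum_k(v_iw_k)(v_jw_k)^*\in D(vw).
$$
\ee
\end{lem}
\begin{proof}
For (1), write $c_i=Wg_i$, and choose a projection $q\in B[\bigcap_ig_i^{-1}Wg_i]$ of trace $\tau(z)/n$. Split $z$ into $n$ projections of $B[W]$ of this trace, and apply Lemma \ref{lem:coset} to each.

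For (2), note that $v_iv_j^*\in B[Wg_ig_j^{-1}W]$. This double coset is $W$ if $c_i=c_j$, and it is disjoint from $W$ otherwise.

Part (3) follows from $Wg_iW_vh_k=Wg_ih_k$ and $\sum_kw_kw_k^*=q(v)$.
\end{proof}

\subsection{A graded F{\o}lner condition}

\begin{assume}
For the rest of this section, $B$ is hyperfinite and $W$ is an open subgroup.
\end{assume}

Recall that a \underline{hypertrace} is a state $\varphi$ on $\bB(L^2(B))$ which extends $\tau$ and satisfies $\varphi(xT)=\varphi(Tx)$ for all $x\in B$ and all $T$. A hyperfinite factor has one. Define a normal conditional expectation on $\bB(L^2(B))$ by
$$
\cE_W(T)=\sum_{c\in W\backslash G}P_cTP_c.
$$

\begin{lem}\label{lem:hypertrace}
There is a hypertrace $\varphi$ with $\varphi\circ\cE_W=\varphi$.
\end{lem}
\begin{proof}
Take any hypertrace $\varphi_0$, and put $\varphi=\varphi_0\circ\cE$, where $\cE(T)=\sum_{g\in G}P_gTP_g$. Since $\cE\circ\cE_W=\cE$, we have $\varphi\circ\cE_W=\varphi$.

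If $x\in B_h$, then $xP_g=P_{hg}x$ for all $g$. Thus $\cE$ agrees with $E_{B[\{e\}]}$ on homogeneous elements, and so on $B$ by normality. Hence $\varphi|_B=\tau$.

For $x\in B_h$ and any $T$, the operator $T_h=\sum_gP_gTP_{hg}$ is bounded, and
$$
\cE(xT)=xT_h,\qquad \cE(Tx)=T_hx.
$$
Therefore $\varphi(xT)=\varphi(Tx)$. By the Cauchy-Schwarz inequality, $|\varphi(xT)|$ and $|\varphi(Tx)|$ are at most $\|x\|_2\|T\|$ for every $x\in B$. So the equality extends to all of $B$.
\end{proof}

We use two known results.

\begin{facts}\label{facts:tools}\mbox{}
\be
\item (\cite[Section 1.2]{Co}, with the Powers-St{\o}rmer inequality) Let $\rho,\rho'$ be positive operators of trace $1$, with spectral projections $p_t,p_t'$ for $(t,\infty)$. Then
$$
\int_0^\infty\|p_t\|_\HS^2\,dt=1\qquad\text{and}\qquad\int_0^\infty\|p_t-p_t'\|_\HS^2\,dt\leq2\|\rho-\rho'\|_1^{1/2}.
$$
\item (Local quantization \cite[Theorem A.1.2]{Po94}) Let $P\subset B$ be an irreducible II$_1$-subfactor, $\mathcal Y\subset B$ finite, and $\eta>0$. There is a nonzero projection $q\in P$ with
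$$
\sum_{y\in\mathcal Y}\|qyq-\tau(y)q\|_2^2\leq\eta^2\tau(q).
$$
If we split $q$ into equal pieces, one of them satisfies the same inequality. So $\tau(q)$ may be taken as small as we like.
\ee
\end{facts}

\begin{lem}\label{lem:folner}
Let $z\in B[W]$ be a nonzero projection, $\cF$ a finite set of unitaries of $zBz$, and $\ep>0$. There are cosets $c_1,\dots,c_n\in W\backslash G$, elements $\xi_i\in zB[c_i]$ which are orthonormal in $L^2(B)$, and scalars $\lambda^u_{ji}$ such that
\begin{equation}\label{eq:folner}
\sum_{i=1}^n\Big\|u\xi_i-\sum_j\lambda^u_{ji}\xi_j\Big\|_2^2<\ep^2n\qquad\text{for all }u\in\cF.
\end{equation}
\end{lem}
\begin{proof}
Left multiplication by $z$ commutes with $P_c$ for every $c\in W\backslash G$. So the state $\varphi(z\,\cdot\,z)/\tau(z)$ on $\bB(zL^2(B))$ is invariant under $\cE_W$ and under conjugation by $\cF$. Approximate it weak* by normal states, and compose these with $\cE_W$. We obtain a net of densities $\rho$ which commute with the $P_c$, and for which $u\rho u^*-\rho\to0$ weakly in the trace class. Passing to convex combinations makes $\sum_{u\in\cF}\|u\rho u^*-\rho\|_1$ arbitrarily small.

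By Facts \ref{facts:tools}(1), such a $\rho$ has a spectral projection $p$ of finite rank $n\geq1$ with $\|upu^*-p\|_\HS^2<\ep^2n$ for all $u\in\cF$. As $p$ commutes with the $P_c$, its range has an orthonormal basis of vectors $\xi_i\in zP_{c_i}L^2(B)$. With $\lambda^u_{ji}=\langle u\xi_i,\xi_j\rangle$, the left side of \eqref{eq:folner} is $\|(1-p)up\|_\HS^2\leq\|upu^*-p\|^2_\HS$.

The inequality is strict, and $zB[c]$ is dense in $zP_cL^2(B)$. So we may perturb the $\xi_i$ into $zB[c_i]$ and orthonormalize them again within each coset.
\end{proof}

\subsection{Local and global approximation}

For a block $v$, let $E_v$ be the orthogonal projection of $L^2(B)$ onto $D(v)$.

\begin{lem}\label{lem:local}
Let $z\in B[W]$ be a nonzero projection, $\cF\subset zBz$ finite, and $\ep>0$. There is a $W$-block $v$ with support $s\leq z$ such that
$$
\|x-(z-s)x(z-s)-E_v(x)\|_2^2\leq\ep^2\tau(s)\qquad\text{for all }x\in\cF.
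$$
\end{lem}
\begin{proof}
The expression inside the norm is linear in $x$. So we may assume that $\cF$ is a self-adjoint set of unitaries of $zBz$, and it suffices to get the bound $2\ep^2\tau(s)$.

Take $\xi_i$ and $c_i=Wg_i$ from Lemma \ref{lem:folner}, and put $r_{u,i}=u\xi_i-\sum_j\lambda^u_{ji}\xi_j$. Let $V=\bigcap_ig_i^{-1}Wg_i$ and $0<\eta<1$. Local quantization for $B[V]\subset B$ gives a nonzero projection $q\in B[V]$ with $n\tau(q)\leq\tau(z)$ and
\begin{equation}\label{eq:quant}
\|q\xi_i^*\xi_jq-\delta_{ij}q\|_2\leq\eta\|q\|_2,\qquad\|r_{u,i}q\|_2^2\leq(\|r_{u,i}\|_2^2+\eta)\tau(q).
\end{equation}
Below, $C$ denotes constants which may depend on the $\xi_i$ and the $\lambda_{ji}^u$, but not on $\eta$ or $q$.

We construct by induction a $W$-block $(v_j)$ with base $q$, labels $c_j$, and support under $z$, such that $\|v_j-\xi_jq\|_2\leq C\eta\|q\|_2$. Given $v_1,\dots,v_{j-1}$, put
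$$
z_j=z-\sum_{i<j}v_iv_i^*\in B[W]\qquad\text{and}\qquad y=z_j\xi_jq\in B[c_j].
$$
By \eqref{eq:quant} and the inductive hypothesis,
$$
\|y-\xi_jq\|_2\leq\sum_{i<j}\|v_i^*\xi_jq\|_2\leq\sum_{i<j}\big(\|\xi_j\|\,\|v_i-\xi_iq\|_2+\eta\|q\|_2\big)\leq C\eta\|q\|_2.
$$
Since $\|y\|\leq\|\xi_j\|$, it follows that $\|y^*y-q\|_2\leq C\eta\|q\|_2$. We have $\tau(z_j)\geq\tau(q)$. So by Lemma \ref{lem:coset}, the polar part of $y$ extends to some $v_j\in B[c_j]$ with $v_j^*v_j=q$ and $v_jv_j^*\leq z_j$. Then $y=v_j|y|$, and
$$
\|v_j-y\|_2=\|q-|y|\|_2\leq\|q-y^*y\|_2.
$$
This completes the induction.

Let $s=s(v)$, so that $\tau(s)=n\tau(q)$, and put $d_u=\sum_{i,j}\lambda^u_{ji}v_jv_i^*\in D(v)$. Then
$$
\|us-d_u\|_2^2=\sum_i\Big\|uv_i-\sum_j\lambda^u_{ji}v_j\Big\|_2^2\leq\sum_i\big(\|r_{u,i}q\|_2+C\eta\|q\|_2\big)^2.
$$
By \eqref{eq:folner} and \eqref{eq:quant}, this is at most $\ep^2\tau(s)$ once $\eta$ is small enough. Now
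$$
u-(z-s)u(z-s)-d_u=(us-d_u)+su(z-s).
$$
The two terms are orthogonal, and $\|su(z-s)\|_2=\|(z-s)(u^*s-d_{u^*})\|_2$. So the squared norm of the sum is at most $2\ep^2\tau(s)$. Since $(z-s)u(z-s)$ is orthogonal to $D(v)$, replacing $d_u$ by $E_v(u)$ can only decrease it.
\end{proof}

\begin{thm}\label{thm:approx}
Let $z\in B[W]$ be a nonzero projection, $\cF\subset zBz$ finite, and $\ep>0$. There is a $W$-block $w$ with support $z$ such that $\|x-E_w(x)\|_2<\ep$ for all $x\in\cF$.
\end{thm}
\begin{proof}
Consider families of $W$-blocks $v$ with orthogonal supports under $z$, whose total support $s$ satisfies
\begin{equation}\label{eq:zorn}
\Big\|x-(z-s)x(z-s)-\sum_vE_v(x)\Big\|_2^2\leq\frac{\ep^2}4\tau(s)\qquad\text{for all }x\in\cF.
\end{equation}
The empty family qualifies, and the condition passes to increasing unions. So there is a maximal family.

Suppose $z'=z-s\neq0$. As $z'\in B[W]$, we may apply Lemma \ref{lem:local} to $z'$, $z'\cF z'$, and $\ep/2$. Adding the resulting block adds an element of $z'Bz'$ to the error in \eqref{eq:zorn}, while the old error is orthogonal to $z'Bz'$. The squared norms add, so the larger family satisfies \eqref{eq:zorn}, a contradiction. Thus $s=z$. Keep finitely many of the blocks, so that each $x\in\cF$ is within $2\ep/3$ of the sum of their algebras $D(v)$.

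It remains to merge these blocks. Let $V$ be the intersection of $W$ and the finitely many groups $W_v$. For large $m$, choose a projection $p\in B[V]$ of trace $\tau(z)/m$. For each $v$, choose as many $t_a\in B[W_v]$ as possible with $t_a^*t_b=\delta_{ab}p$ and $t_at_a^*\leq q(v)$. The elements $v_it_a$, for all $v$, $i$, and $a$, form a $W$-block with base $p$. The part of $z$ outside its support has trace a multiple of $\tau(p)$. So we can complete it to a $W$-block $w$ with support $z$ by adding partial isometries from $B[W]$.

The algebra $D(w)$ contains $\sum_av_it_at_a^*v_j^*$, which is within $\tau(p)^{1/2}$ of $v_iv_j^*$. Taking $m$ large finishes the proof.
\end{proof}

\section{Classification}\label{sec:classification}

We first prove the two halves of Theorem \ref{thm:main}, and then we recover $G$ from the standard invariant.

\subsection{Uniqueness}

\begin{thm}\label{thm:unique}
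If $B$ and $\widetilde B$ are hyperfinite $G$-graded factors, there is an isomorphism $B\to\widetilde B$ which maps $B[K]$ onto $\widetilde B[K]$.
\end{thm}
\begin{proof}
Call $(v,\widetilde v)$ a \underline{matched pair} if $v$ and $\widetilde v$ are $K$-blocks in $B$ and $\widetilde B$ with support $1$ and the same labels. The blocks consisting of the single element $1$ form such a pair. A matched pair gives a trace preserving isomorphism
$$
D(v)\to D(\widetilde v),\qquad v_iv_j^*\mapsto\widetilde v_i\widetilde v_j^*.
$$
By Lemma \ref{lem:blocks}(2), it intertwines the expectations onto $B[K]$ and $\widetilde B[K]$.

Let $(v,\widetilde v)$ be matched, let $\cF\subset B$ be finite, and let $\ep>0$. Put $W=K_v=K_{\widetilde v}$. Apply Theorem \ref{thm:approx} to the projection $q(v)\in B[W]$ and the elements $v_i^*xv_j$ with $x\in\cF$. This gives a $W$-block $w$ with support $q(v)$ whose algebra approximates these elements as well as we like. Since
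$$
x=\sum_{i,j}v_i(v_i^*xv_j)v_j^*,
$$
we can arrange that every $x\in\cF$ is within $\ep$ of $D(vw)$.

By Lemma \ref{lem:blocks}(1), there is a $W$-block $\widetilde w$ in $\widetilde B$ with support $q(\widetilde v)$ and the same labels as $w$. By Lemma \ref{lem:blocks}(3), the pair $(vw,\widetilde v\widetilde w)$ is matched, and its isomorphism extends that of $(v,\widetilde v)$.

The same step works with $B$ and $\widetilde B$ exchanged. Alternating the two steps along $\|\cdot\|_2$-dense sequences, we obtain a trace preserving isomorphism between weakly dense subalgebras which intertwines the expectations. It extends to the required isomorphism.
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop:necessary}
If there is a hyperfinite $G$-graded factor, then $G$ is amenable.
\end{prop}
\begin{proof}
For $f\in\cU(G)$, put $m_f=\sum_gf(g)P_g$. Suppose $f$ is constant on the cosets $Wg$, and let $h\in G$. By Lemma \ref{lem:coset}, there is a unitary $u\in B[Wh]$. It maps the range of $P_g$ into the range of $P_{Whg}$, so $u^*m_fu=m_{f(h\,\cdot)}$. Hence for any hypertrace $\varphi$, the map $f\mapsto\varphi(m_f)$ is a left invariant mean.
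\end{proof}

\begin{prop}\label{prop:model}
If $G$ is amenable, there is a hyperfinite $G$-graded factor $B$ such that $B[K]$ contains a Cartan subalgebra of $B$.
\end{prop}
\begin{proof}
Fix a decreasing neighborhood basis $(V_k)$ of open subgroups. Fix also a sequence $(h_k)$ in which every element of a countable dense subset of $G$ occurs infinitely often.

We choose finite sets $J_k$ and maps $\gamma_k:J_k\to G$ by induction, starting with $|J_1|=2$ and $\gamma_1\equiv e$. For $\bar j\in J_1\times\dots\times J_k$, write $\gamma(\bar j)=\gamma_1(j_1)\cdots\gamma_k(j_k)$. Let $\gamma_{k+1}$ be given by Lemma \ref{lem:reiter} for $V_k$, $\ep=2^{-k}$, and the set of all $\gamma(\bar j)$ and $h_k\gamma(\bar j)$.

Let $B=\bigotimes_kM_{J_k}(\C)$, and give the matrix unit $e_{\bar i\bar j}$ the degree $\gamma(\bar i)\gamma(\bar j)^{-1}$. This is consistent with $e_{\bar i\bar j}=\sum_le_{\bar il,\bar jl}$. Let $B_g$ be the span of the matrix units of degree $g$. Then (G1) holds, and the $B_g$ span a dense subalgebra. The diagonal Cartan subalgebra lies in $B[V]$ for every subgroup $V$.

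Fix $\bar j$ of length $k$. The distributions of $V_kh_k\gamma(\bar j)\gamma_{k+1}(l)$ and $V_k\gamma(\bar j)\gamma_{k+1}(l)$ are at distance less than $1$, so their supports meet. Thus $\gamma(\bar jl')\gamma(\bar jl)^{-1}\in V_kh_k$ for some $l,l'$. This proves (G2).

For (G3), let $f\in B[V]'\cap B$ with $\|f\|\leq1$. Then $f$ is diagonal. Its expectation $f_k$ onto the first $k$ tensor factors commutes with the matrix units there whose degree is in $V$. So $f_k(\bar j)=F_k(V\gamma(\bar j))$ for a function $F_k$ on $V\backslash G$ bounded by $1$. We have
$$
f_k(\bar j)=\frac1{|J_{k+1}|}\sum_lF_{k+1}\big(V\gamma(\bar j)\gamma_{k+1}(l)\big).
$$
Once $V_k\subset V$, this is within $2^{-k}$ of the average of $F_{k+1}(V\gamma_{k+1}(l))$, which does not depend on $\bar j$. As $f_k\to f$ in $L^2$, $f$ is a scalar.
\end{proof}

Theorem \ref{thm:unique} and these two propositions prove Theorem \ref{thm:main}.

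\begin{proof}[Proof of Corollary \ref{cor:groups}]
The factors $L\Gamma$ and $R\rtimes\Gamma$ are hyperfinite \cite{Co}. By Example \ref{ex:groups}, both inclusions are $G$-subfactors for the closure $G$. By Theorem \ref{thm:main}, both are isomorphic to the subfactor of Proposition \ref{prop:model}.
\end{proof}

\begin{ex}\label{ex:highly}
Let $I$ be infinite. Suppose $\Gamma\subset\Sym(I)$ is countable, amenable, and highly transitive, and that each $g\neq e$ moves infinitely many points. The closure of $\Gamma$ is $\Sym(I)$, and Lemma \ref{lem:icc} applies. Hence, for a point stabilizer $H$,
$$
(LH\subset L\Gamma)\cong(R\rtimes\Stab(1)\subset R\rtimes S_\infty).
$$
One such $\Gamma$ is the locally finite group of permutations of dyadic intervals of equal length, acting on the dyadic rationals in $[0,1)$. Another is the topological full group of any minimal homeomorphism of the Cantor set, acting on an orbit. The latter is amenable by \cite{JM}.
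\end{ex}

\subsection{Recovering the group}

Let $\widetilde G\subset\Sym(\widetilde I)$ be a second closed transitive group. By Proposition \ref{prop:centralizers}, we may work with
$$
\cQ_n=\End_G(\ell^2(I^n))\qquad\text{and}\qquad\widetilde\cQ_n=\End_{\widetilde G}(\ell^2(\widetilde I^n)).
$$
Let $\sigma\in\cQ_2$ and $\widetilde\sigma\in\widetilde\cQ_2$ be the flips. Suppose $\theta:\widetilde\cQ_\bullet\to\cQ_\bullet$ is a family of $*$-isomorphisms which preserves tensor products and satisfies $\theta(\widetilde d)=d$.

\begin{lem}\label{lem:flip}
If $G$ has no nontrivial abelian normal subgroup, then $\theta(\widetilde\sigma)=\sigma$.
\end{lem}
\begin{proof}
Write $\theta(\widetilde\sigma)=\sigma r$ with $r\in\cQ_2$ unitary. Since $\widetilde\sigma^2=1$, we have $\sigma r\sigma=r^*$.

Number the legs of $\ell^2(I^{n+1})$ from $0$ to $n$, and let $\sigma_k$ flip legs $k-1$ and $k$. For $t\in\cQ_n$, the product $\sigma_n\cdots\sigma_1$ conjugates $1\otimes t$ to $t\otimes1$. The same identity holds for $\widetilde G$, and
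$$
\theta(\widetilde\sigma_n\cdots\widetilde\sigma_1)=\sigma_n\cdots\sigma_1\,r_{0n}\cdots r_{01}.
$$
Therefore
\begin{equation}\label{eq:natural}
r_{0n}\cdots r_{01}\text{ commutes with }1\otimes\cQ_n.
\end{equation}

Taking $\sigma\in\cQ_2$ in \eqref{eq:natural} shows that $r_{01}$ commutes with $r_{02}$, and hence with $r_{02}^*$. So the slices $(\id\otimes\omega)(r)$ generate an abelian von Neumann algebra $\cZ$ on $\ell^2(I)$. Since $\sigma r\sigma=r^*$, we have $r\in\cZ\,\overline\otimes\,\cZ$. As $r$ is $G$-invariant, $\pi(G)$ normalizes $\cZ$. Thus $\{g:\pi(g)\in\cZ\}$ is an abelian normal subgroup of $G$, and it is trivial.

Disintegrate $r$ over its first leg as a field of unitaries $U\in\cZ$. By \eqref{eq:natural} and separability, almost every $U$ has the property that $U^{\otimes n}$ commutes with $\cQ_n$ for all $n$. For such a $U$:
\begin{itemize}
\item Commutation with $d$ forces $U\delta_a=\lambda_a\delta_{ga}$ for a permutation $g$ and phases $\lambda_a$.
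\item Commutation with the indicator functions of orbits gives $g\in G$.
\item Commutation with the partial isometry $\delta_{(a,a,b)}\mapsto\delta_{(a,b,b)}$ gives $\lambda_a=\lambda_b$.
\end{itemize}
Hence $\pi(g)\in\cZ$, so $g=e$ and $U$ is a scalar. This shows $r\in\cZ\otimes1$. Using $\sigma r\sigma=r^*$ again, $r$ is a scalar. Both $\sigma$ and $\theta(\widetilde\sigma)$ act as the identity on the range of $d$, so $r=1$.
\end{proof}

\begin{lem}\label{lem:recover}
If $\theta(\widetilde\sigma)=\sigma$, then $G$ and $\widetilde G$ are isomorphic as permutation groups.
\end{lem}
\begin{proof}
The map $\theta$ preserves all permutations of the legs. So it preserves the projection $d_n\in\cQ_{2n}$ onto the span of the vectors $\delta_{\bar a}\otimes\delta_{\bar a}$, which is a product of conjugates of $d\otimes1$. An operator $t\in\cQ_n$ is diagonal exactly when $t\otimes1$ commutes with $d_n$. The minimal projections among the diagonal operators are the indicator functions of orbits. Hence $\theta$ induces bijections between the orbits in $I^n$ and those in $\widetilde I^n$. These respect permuting coordinates, deleting the last coordinate, and equality of coordinates.

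Suppose $\bar a\in I^n$ and $\bar b\in\widetilde I^n$ lie in corresponding orbits, and let $a\in I$. The orbit corresponding to that of $(\bar a,a)$ projects onto the orbit of $\bar b$, so it contains some $(\bar b,b)$. The same holds with the two sets exchanged. Going back and forth, we get a bijection $f:I\to\widetilde I$ such that $\bar a$ and $f(\bar a)$ lie in corresponding orbits for every tuple $\bar a$ of distinct points. Both groups are closed, so $fGf^{-1}=\widetilde G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariant}]
The implication $(1)\Rightarrow(2)$ is clear, and $(2)\Rightarrow(3)$ follows from Proposition \ref{prop:centralizers} and Lemmas \ref{lem:flip} and \ref{lem:recover}. For $(3)\Rightarrow(1)$, use transitivity to match the base points, and apply Theorem \ref{thm:unique}.
\end{proof}

\section{An obstruction to hyperfiniteness}\label{sec:obstruction}

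In this section, $A\subset B$ is an arbitrary II$_1$-subfactor, with no grading.

\subsection{Normalized partial traces}

At infinite index, the operator valued weights of \cite{Pe} may be infinite on every nonzero positive element of $\cQ_n$. Hyperfiniteness provides a bounded substitute.

\begin{prop}\label{prop:partial}
If $B$ is hyperfinite, there are unital completely positive maps $\Phi_n:\cQ_{n+1}\to\cQ_n$ such that, for $x\in\cQ_{n+1}$ and $y,y'\in\cQ_n$,
$$
\Phi_n\big((1\otimes y)\,x\,(1\otimes y')\big)=y\,\Phi_n(x)\,y'\qquad\text{and}\qquad\Phi_{n+1}(x\otimes1)=\Phi_n(x)\otimes1.
$$
\end{prop}
\begin{proof}
The vector $\xi=\widehat1\otimes\widehat1\in X$ is right bounded with $\langle\xi|\xi\rangle_B=1$. So $L_n:X^n\to X^{n+1}$, $\eta\mapsto\xi\otimes\eta$, is an isometry of right modules. It satisfies $L_ny=(1\otimes y)L_n$ for $y\in\cQ_n$, and $L_{n+1}=L_n\otimes1$.

Let $U_k$ be the unitary groups of an increasing sequence of matrix subalgebras generating $B$, and fix a free ultrafilter $\omega$. Define
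$$
\Phi_n(x)=\lim_{k\to\omega}\int_{U_k}u\,L_n^*xL_n\,u^*\,du,
$$
where $u$ acts on the left and the limit is in the weak* topology. This operator commutes with both actions of $B$. The first identity holds because $y$ and $y'$ commute with $u$. The second holds because $T\mapsto T\otimes1$ is a normal homomorphism on right module maps which respects the left action of $B$.
\end{proof}

\begin{rem}\label{rem:finite}
At finite index, such maps exist for every subfactor: close up the leftmost strand and normalize.
\end{rem}

\subsection{Invariant measures}

Call $S\subset I$ \underline{definable} if it is invariant under $G_{\bar b}$ for some finite tuple $\bar b$. The definable sets form a $G$-invariant Boolean algebra. Finitely additive probability measures on it are known in model theory as Keisler measures.

\begin{thm}\label{thm:measure}
Suppose $B$ is hyperfinite and $\cQ_n\cong\End_G(\ell^2(I^n))$ for all $n$, compatibly with tensor products. Then the definable subsets of $I$ carry a $G$-invariant finitely additive probability measure.
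\end{thm}
\begin{proof}
Transport the maps $\Phi_n$ to the algebras $\End_G(\ell^2(I^n))$. Let $S$ be invariant under $G_{\bar b}$, where $\bar b\in I^n$. Let $p_{S,\bar b}\in\cQ_{n+1}$ be the indicator function of $G\cdot(S\times\{\bar b\})$, and put
$$
m(S,\bar b)=\langle\Phi_n(p_{S,\bar b})\delta_{\bar b},\delta_{\bar b}\rangle.
$$

For another tuple $\bar c$, we have $p_{S,\bar b\bar c}=(p_{S,\bar b}\otimes1)(1\otimes y)$, where $y$ is the indicator function of the orbit of $\bar b\bar c$. So Proposition \ref{prop:partial} gives $m(S,\bar b\bar c)=m(S,\bar b)$. Permutations of the legs lie in $\cQ_n$, so the first identity of that proposition shows that $m(S,\bar b)$ does not change when $\bar b$ is reordered. If $S$ is also invariant under $G_{\bar c}$, we get
$$
m(S,\bar b)=m(S,\bar b\bar c)=m(S,\bar c\bar b)=m(S,\bar c).
$$
Thus $m(S)=m(S,\bar b)$ is well defined.

Using a common tuple, we see that $m$ is nonnegative and finitely additive, with $m(I)=1$. Finally, $p_{gS,g\bar b}=p_{S,\bar b}$, and $\Phi_n(p_{S,\bar b})$ commutes with $\pi(g)$. Hence $m(gS)=m(S)$.
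\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thompson}]
Thompson's group $T$ acts on the dyadic points $I$ of the circle with stabilizer $F$. For each $n$, it is transitive on positively ordered $n$-tuples of distinct points \cite{CFP}. So its closure $G$ is the group of all permutations of $I$ preserving the cyclic order. The hypotheses of Lemma \ref{lem:icc} hold, and thus $LF\subset LT$ is a $G$-subfactor.

The group $G$ has finitely many orbits in $I^{2n}$, so $A_1'\cap A_{2n+1}$ is finite dimensional by Proposition \ref{prop:centralizers}. The shift isomorphisms $A_0'\cap A_k\cong A_2'\cap A_{k+2}$ of \cite{EN} then show that all higher relative commutants are finite dimensional.

The half-open arcs $[a,b)\subset I$ with $a\neq b$ are definable, and they form a single $G$-orbit. The set $I$ is a disjoint union of two such arcs, and also of three. An invariant measure would give each arc both mass $1/2$ and mass $1/3$. Now apply Theorem \ref{thm:measure}.
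\end{proof}

For some classes of groups, our necessary and sufficient conditions agree. Say that $G$ has a \underline{hyperfinite model} if the tower $\End_G(\ell^2(I^\bullet))$, with its tensor product, is the tower $\cQ_\bullet$ of some hyperfinite subfactor.

\begin{cor}\label{cor:five}
Suppose that $K$ is compact, or that $I$ is infinite and $G$ is transitive on the $n$-element subsets of $I$ for every $n$. Then $G$ has a hyperfinite model if and only if it is amenable.
\end{cor}
\begin{proof}
An amenable group has a hyperfinite model by Propositions \ref{prop:model} and \ref{prop:centralizers}. Conversely, suppose $G$ has one, and let $m$ be the measure of Theorem \ref{thm:measure}.

If $K$ is compact and $f\in\cU(G)$, then $gK\mapsto\int_Kf(gk)\,dk$ is a bounded function on $I$ which is invariant under an open subgroup. Integrating it against $m$ defines a left invariant mean on $\cU(G)$.

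In the second case, Cameron's theorem \cite{Ca} says that $G$ is $\Sym(I)$, or the automorphism group of a dense linear order without endpoints, of its betweenness relation, of a dense cyclic order, or of its separation relation. The first group has a dense locally finite subgroup, the second is amenable by \cite{Pes}, and the third contains the second with index $2$. So these three are amenable. For the last two, the argument with arcs shows that $m$ cannot exist.
\end{proof}

\end{document}
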